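\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ot}{\tilde O}
\newcommand{\F}{\mathcal F}
\begin{document}

\title{How many universality classes does transport in time-dependent random potentials have?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The long-time motion of a classical particle is determined for one-dimensional Gaussian potentials that are random in space and time, with smooth, rapidly decaying correlations and a finite correlation time. Newton's equation is treated at fixed potential strength, without the Fokker-Planck approximation. That approximation predicts infinitely many universality classes, in some of which the energy grows more slowly than any power. It is proved that there are exactly three, with $\langle v^2\rangle$ growing as $t^{2/5}$, $t^{2/7}$ and $t^{2/9}$. All the slower classes collapse onto the last one, because the particle resonates with beats between pairs of waves. In each class the prefactor, the limiting velocity distribution and the joint scaling limit of velocity and position are obtained. For optical speckle potentials, whose Fokker-Planck diffusion coefficient vanishes or is exponentially small at large velocity, the finite-time coefficient is shown to decay only as $v^{-7}$ and is computed explicitly.
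\end{abstract}
\maketitle

A particle in a potential that fluctuates in space and time gains energy on average. This stochastic acceleration has a long history \cite{Sturrock}, and its wave analog has been observed in optics \cite{Levi}. It is usually described by a Fokker-Planck equation for the velocity. For generic smooth potentials the diffusion coefficient decays as $D(v)\sim|v|^{-3}$, which gives $\langle v^2\rangle\sim t^{2/5}$ \cite{Golubovic,Rosenbluth,Arvedson,Aguer,Bezuglyy}. Aguer et al.\ remarked that in one dimension the exponent changes if the scatterers have zero spatial mean \cite{Aguer}. Krivolapov and Fishman classified the one-dimensional possibilities within the Fokker-Planck approximation \cite{KF1,KF2}. They found that $D(v)$ may decay as an arbitrarily high power, decay faster than every power, or vanish above some velocity. They left open what happens beyond this approximation, and how the position spreads. In this Letter we answer both questions for a broad family of Gaussian potentials, and find that only three of the classes survive.

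The closest rigorous works known to us treat a weak-coupling limit \cite{KP}, a static non-gradient force in dimension $d\ge4$ \cite{DK}, and a Markov chain of independent collisions in dimension $d>5$ \cite{Soret}. In those settings the particle stays away from low velocities. Here the coupling is fixed, and the particle returns again and again to low velocities, where perturbation theory does not apply.

We study
\begin{equation}
\dot x=v,\qquad \dot v=-V_x(x,t),\qquad x(0)=0,
\label{newton}
\end{equation}
where letter subscripts $x,t$ denote partial derivatives. The potential is a nonzero, centered, stationary Gaussian field. Its correlation function and power spectral density (PSD) are related by
\begin{equation}
C(x,t)=\langle V(x,t)V(0,0)\rangle=\int\dd k\,\dd\omega\,S(k,\omega)\,e^{i(kx-\omega t)} .
\end{equation}
We assume that $C$ is a Schwartz function and vanishes for $|t|\ge1$, which fixes the unit of time. The strength of $V$ is arbitrary. The initial velocity is independent of $V$ and has a bounded density $P_0$ of compact support, which may be as narrow as we like.

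The class of the potential is read off from the line $k=0$. Put $m=0$ if $S(0,\cdot)\not\equiv0$. Put $m=1$ if $S(0,\cdot)\equiv0$ but $\partial_k^2S(0,\cdot)\not\equiv0$. Put $m=2$ in \emph{all} other cases. Let
\begin{equation}
n=2m+3,\qquad \nu=n+2,
\end{equation}
and let $D=D_n$, where
\begin{align}
D_3&=\pi\int\dd\omega\,\omega^2S(0,\omega),\qquad
D_5=\frac{\pi}{2}\int\dd\omega\,\omega^4\,\partial_k^2S(0,\omega),\label{D35}\\
D_7&=\frac{\pi}{24}\int\dd\omega\,\omega^6\,\partial_k^4S(0,\omega)
+\frac{\pi}{2}\int\dd k\,\dd\omega\,\dd\omega'\,(\omega-\omega')^2S(k,\omega)S(k,\omega').\label{D7}
\end{align}
In every case $D>0$. For $m=2$ the first term of (\ref{D7}) is nonnegative, and the second is positive for any nonzero continuous $S$. Let $Y$ be the diffusion with $Y(0)=0$ and generator
\begin{equation}
L=D\,\partial_y|y|^{-n}\partial_y
\end{equation}
that spends no time at the origin and crosses it without bias, meaning that $\mathrm{sgn}(Y)|Y|^{n+1}$ is a local martingale. \emph{We will prove that, as $\lambda\to\infty$,}
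\begin{equation}
\left(\frac{v(\lambda^\nu t)}{\lambda},\ \frac{x(\lambda^\nu t)}{\lambda^{\nu+1}}\right)\longrightarrow\left(Y(t),\ \int_0^tY(s)\,\dd s\right)
\label{main}
\end{equation}
\emph{in distribution as continuous processes, with convergence of all moments at fixed $t$, and that $Y(t)$ has the density}
\begin{equation}
P(y,t)=\frac{(\nu^2Dt)^{-1/\nu}}{2\,\Gamma(1+1/\nu)}\exp\left(-\frac{|y|^\nu}{\nu^2Dt}\right).
\label{density}
\end{equation}
In particular, as $t\to\infty$,
\begin{equation}
\langle v^2\rangle\sim\frac{\Gamma(3/\nu)}{\Gamma(1/\nu)}(\nu^2Dt)^{2/\nu},\qquad
\langle x^2\rangle\sim\Big\langle\Big(\int_0^1Y\,\dd s\Big)^2\Big\rangle\,t^{2+2/\nu}.
\label{moments}
\end{equation}

The last term of (\ref{D7}) has a simple interpretation. The Fokker-Planck coefficient $D_{\rm FP}(v)=\pi\int\dd k\,k^2S(k,kv)$ counts the resonances $kv=\omega$ with single waves. At large $v$ these require $k\approx0$, so they can be removed by emptying the spectrum near that line. The particle also resonates with the beat of two waves, when $(k-k')v=\omega-\omega'$. At large $v$ this requires only $k\approx k'$, and such pairs cannot be removed. The beats form the ponderomotive potential $V^2/2v^2$, whose square supplies a factor $v^{-4}$ on top of the usual $|v|^{-3}$. Beat resonances are familiar in plasma physics as nonlinear Landau damping \cite{Sagdeev,Sugaya}. What we show is that they end the hierarchy of classes.

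The proof has three parts: an estimate for one time step of a fast particle, an ergodic theorem that controls slow particles, and the passage to the limit. Since $S\ge0$, a zero of finite order in $k$ has even order, so $S/k^{2m}$ is a Schwartz function. We may therefore write $V=\partial_x^mU$, where $U$ is a centered stationary Gaussian field with this PSD. Its correlation function $C_U$ decays in $x$ and satisfies $(-\partial_x^2)^mC_U=C$, so it also vanishes for $|t|\ge1$. Almost surely $U$ is smooth and its derivatives grow more slowly than any power of $|x|+|t|$. Hence solutions of (\ref{newton}) exist for all times.

We follow the field as seen from the particle. With $v=v(0)$ and $\mathbb P$ the law of $U$, define
\begin{equation}
T_t(v,U)=\big(v(t),\,U(x(t)+\cdot\,,t+\cdot)\big),\qquad \dd\mu=\dd v\,\dd\mathbb P(U).
\end{equation}
The flow $T_t$ preserves the infinite measure $\mu$. To see this, take $p\ge0$ and write $\int p\circ T_t\,\dd\mu$, by stationarity, as an integral over starting points $(x,v)$ with a weight $\alpha(x)$ of integral one. Change variables to the final point $(x',v')$, with Jacobian one, and shift $U$ by $(x',t)$. The weight becomes $\alpha(x'-\Delta)$, where the displacement $\Delta$ depends only on $v'$ and the shifted field. It integrates to one over $x'$, leaving $\int p\,\dd\mu$. For integer $j$ we write $p_j=p\circ T_j$, so that $v_j=v(j)$. Invariance gives
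\begin{equation}
\langle p_j\rangle\le(\max P_0)\int p\,\dd\mu\qquad(p\ge0).
\label{liouville}
\end{equation}
Let $\F_t$ be generated by $v(0)$ and by $U$ at times up to $t$. The field at times $\ge t+1$ is independent of $\F_t$. It remains so, with the same law, after a spatial shift by an $\F_t$-measurable amount.

Large values of the field are separated off as follows. Fix a small $\delta>0$ and a large $v_*$, and let
\begin{equation}
N=1+\sup_{x\in\mathbb R,\ -1\le t\le5}\ (1+|x|)^{-\delta}\max_{|\beta|\le6}|\partial^\beta U(x,t)| .
\end{equation}
Summing over unit squares shows that $N$ has finite moments of all orders. Call $(v,U)$ good if $|v|\ge2v_*$ and $N\le|v|^\delta$, and bad otherwise. Let $b=(1+|v|+N)^M$ at bad points and $b=0$ at good points, where $M$ is a sufficiently large constant. Then $\int b^r\dd\mu<\infty$ for every $r>0$, and by (\ref{liouville}) the moments of $b_j$ are bounded uniformly in $j$. For $0\le t\le5$ we have $|\dot v|\le N(1+|x|)^\delta$. This gives $|v(t)|\lesssim|v|+N^2$ at all points, and $|v(t)-v|\lesssim|v|^{2\delta}$ at good points. Thus
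\begin{equation}
\sup_{0\le t\le5}|v(t)-v|\lesssim|v|^{1/2}+b .
\label{apriori}
\end{equation}
Here $\lesssim$ hides constants that do not depend on $v$, $U$, $j$ or $\lambda$.

Most of the velocity change of a fast particle is a reversible oscillation, which we now remove by a canonical transformation. We take $v>0$; the other sign follows by reflecting $x$, which preserves the hypotheses and $D$. Introduce a corrected velocity $u$, and $I=u^2/2$, through
\begin{equation}
\tfrac12v^2+V=I+\sigma_t(x,t,I),\qquad
\sigma=0,\quad \frac Uu,\quad \frac{U_x}{u}-\frac{U_t}{u^2}\qquad\text{for }m=0,1,2.
\label{defu}
\end{equation}
Call $(v,U)$ regular if $|v|\ge v_*$ and the derivatives of $U$ of order at most two at the particle are bounded by $|v|^{1/2}$. At regular points (\ref{defu}) has a unique solution with $|u-v|\le1$. At other points set $u=v$. A particle that starts at a good point stays regular for $0\le t\le5$. Expanding the square root gives
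\begin{equation}
Q(x,t,I):=\sqrt{2(I+\sigma_t-V)}+\sigma_x-u=\frac{W}{u^{m+1}}+O(u^{-m-2}),
\label{Q}
\end{equation}
where
\begin{equation}
W=-U,\quad U_t,\quad -U_{tt}-\tfrac12V^2\qquad\text{for }m=0,1,2.
\end{equation}
All coefficients of this series in $1/u$ are polynomials in derivatives of $U$. Use $x$ as the independent variable, and let the subscript $I$ denote $\partial_I=u^{-1}\partial_u$. From $\dd t/\dd x=1/v$ and $\dd(v^2/2+V)/\dd x=V_t/v$ we obtain the exact equations
\begin{equation}
(1+\sigma_{tI})\frac{\dd I}{\dd x}=-Q_t,\qquad
\frac{\dd}{\dd x}(t+\sigma_I)=\frac1u+Q_I+\sigma_{II}\frac{\dd I}{\dd x}.
\label{exact}
\end{equation}
The diffusion constant will arise as the integral of the even function $K(y)=\langle W_t(y,0)W_t(0,0)\rangle$,
\begin{equation}
\int_0^\infty K(y)\,\dd y=\pi\int\dd\omega\,\omega^2S_W(0,\omega)=D,
\label{GK}
\end{equation}
where $S_W$ is the PSD of $W-\langle W\rangle$. For $m=0,1$ the last equality is (\ref{D35}). For $m=2$ the fields $U_{tt}$ and $V^2$ are uncorrelated, and $V^2/2$ has covariance $C^2/2$. Thus $S_W=\omega^4S/k^4+\frac12S*S$, which gives (\ref{D7}) because $S(-k,-\omega)=S(k,\omega)$.

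We can now state the one-step estimate. Let $\varphi\in C^3(\mathbb R)$ satisfy $|\varphi^{(i)}(u)|\le A(1+|u|)^{a-i}$ for $0\le i\le3$, and $|L\varphi|\le A$ for $0<|u|\le1$. Fix a smooth $\kappa\ge0$ supported in $[2,3]$ with integral one, and put $\Phi=\int\dd t\,\kappa(t)\varphi(u(t))$. \emph{Then}
\begin{equation}
\Phi_1-\Phi=L\varphi(v)+\xi+e,\qquad
\langle\xi_j|\F_j\rangle=0,\qquad
|e|\lesssim A\big[(1+|v|)^{a-\nu-1/2}+b\big],
\label{step}
\end{equation}
\emph{where $\xi$ and $e$ are linear in $\varphi$, and $\int\xi\,\dd\mathbb P=0$ for each $v$.} Here $M$ and the hidden constant may depend on $a$.

To prove (\ref{step}), start at a good point. Write $\Ot(v^{c})$ for $O(v^{c+c'\delta})$ with an absolute constant $c'$. Let $\chi(t)=\int_{t-1}^t\kappa$, which is supported in $[2,4]$ and has integral one. Integration by parts and (\ref{exact}) give
\begin{equation}
\Phi_1-\Phi=-\int\frac{G}{1+\sigma_{tI}}\,\dd x,\qquad G=\chi(t)\,\psi(I)\,Q_t,\qquad \psi=\varphi'(u)/u,
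\label{increment}
\end{equation}
along the trajectory, over a distance $O(v)$. In this region $Q=\Ot(v^{-m-1})$, $\sigma=\Ot(v^{-1})$ and $G=\Ot(Av^{a-m-3})$. The $t$-derivatives used below obey the same bounds, and each $I$-derivative gains a factor $v^{-2}$.

Let $u_0,I_0$ be the initial values of $u,I$. We expand around the straight line $I=I_0$, $t^\circ(x)=\sigma_I(0,0,I_0)+x/u_0$. Put $\eta=v^{-2}$ for $m=0$ and $\eta=v^{-3}$ for $m=1,2$. In all three cases
\begin{equation}
v^{-m-2}\le\eta,\qquad \eta^2\le v^{-m-4}.
\label{eta}
\end{equation}
By (\ref{exact}), $I-I_0=\Ot(v^{-m})$. Hence $(I-I_0)/v^2$, $t-t^\circ$, $\sigma_I$ and $\sigma_{tI}$ are all $\Ot(\eta)$. The term $\sigma_{II}\,\dd I/\dd x$ vanishes for $m=0$, and otherwise integrates to $\Ot(v^{-m-5})$, which is $\Ot(\eta^2)$. Inserting these bounds into (\ref{exact}) once more, and using $1/u=1/u_0-(I-I_0)/u_0^3+\Ot(v^{-2m-5})$, we find
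\begin{align}
I-I_0&=-\int_0^xQ_t^*\,\dd x'+\Ot(v^2\eta^2),\\
t-t^\circ&=-\sigma_I+\int_0^x\Big[Q_I^*+\frac{x-x'}{u_0^3}Q_t^*\Big]\dd x'+\Ot(\eta^2).
\end{align}
On the right, and from now on, fields are evaluated on the straight line, at $x'$ if starred and at $x$ otherwise. Taylor expansion of (\ref{increment}) then gives $\Phi_1-\Phi=Z+\Ot(Av^{a-m-2}\eta^2)$, with
\begin{equation}
Z=\int\dd x\Big\{-G+\partial_t(G\sigma_I)+\int_0^x\dd x'\Big[G_IQ_t^*-G_tQ_I^*-\frac{x-x'}{u_0^3}G_tQ_t^*\Big]\Big\}.
\label{Z}
\end{equation}
By (\ref{eta}) the error is $\Ot(Av^{a-\nu-1})$. With an error of the same size we truncate the series (\ref{Q}) after the term $u^{-8}$. Then $Z$ is defined at all regular points, and for given $u_0$ and $t^\circ$ it is a polynomial in the field.

Let $\bar Z$ be the Gaussian average of $Z$ with the $\F_0$-measurable data $u_0$ and $t^\circ$ frozen. We claim that $\langle Z|\F_0\rangle=\bar Z$. The fields $G$, $G_t$, $G_I$ have zero mean by stationarity, and vanish unless $t=t^\circ(x)\ge2$. The first two terms of (\ref{Z}) are thus independent of $\F_0$. Each remaining term is a product of one of these fields with a factor at an earlier time $t'$. If $t'>t-1$, both factors are independent of $\F_0$. If $t'\le t-1$, conditioning on $\F_{t-1}$ shows that the conditional and the unconditional mean are both zero. This proves the claim. The same argument applies to $Z_j$ and $\F_j$, since $x(j)$ is $\F_j$-measurable.

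It remains to compute $\bar Z$. The first term of (\ref{Z}) has zero mean. The second has mean $\chi'(t^\circ(x))$ times a constant, which integrates to zero. By Wick's theorem the other means are built from Schwartz functions of the separation $(y,y/u_0)$, where $y=x-x'$. We may extend the $y$-integral to infinity, and then the terms containing $\chi'$ again integrate to zero. The term with $u_0^{-3}$ is $O(Av^{a-\nu-1})$. The error is of the same order if we replace $Q$ by $qW$, with $q=u^{-m-1}$, and the separation by $(y,0)$. Finally $\langle W_{tt}(y,0)W(0,0)\rangle=-K(y)$ and $\int\chi\,\dd x=u_0$. Up to $O(Av^{a-\nu-1})$ we therefore have, by (\ref{GK}),
\begin{equation}
\bar Z=u_0\big[(\psi q)_I\,q+\psi q\,q_I\big]D=D\,\partial_u\big(u^{-2m-3}\varphi'\big)\big|_{u_0}=L\varphi(u_0),
\end{equation}
and $L\varphi(u_0)=L\varphi(v)$ to the same accuracy. Set $\xi=Z-\bar Z$ at regular points and $\xi=0$ elsewhere, and let (\ref{step}) define $e$. At good points $e=\Ot(Av^{a-\nu-1})$, which suffices when $\delta$ is small. At bad points every term is bounded by $A$ times a polynomial in $|v|$ and $N$, so $|e|\lesssim Ab$. This proves (\ref{step}).

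A first consequence is a bound on the moments. Take $\varphi=|u|^{a}$ with $a=\nu,2\nu,\dots$. Then (\ref{step}) gives $\langle\Phi_{j+1}-\Phi_j\rangle\lesssim\langle(1+|v_j|)^{a-\nu}\rangle$, and $|v|^a\le2^a\Phi+b$. Induction on $a$, together with (\ref{apriori}) and H\"older's inequality, yields
\begin{equation}
\langle|v(t)|^r\rangle\lesssim(1+t)^{r/\nu}\qquad\text{for all }r>0.
\label{upper}
\end{equation}
It follows that $T_1$ is conservative, that is, has no wandering set of positive measure. Indeed, suppose that $B\subset\{|v|\le R\}$ has disjoint images $T_jB$ and $\mu(B)>0$. Apply (\ref{upper}) with $P_0$ uniform on $[-R,R]$. For a large constant $c$ and all $0\le j\le J$, at least half of $T_jB$ lies in $\{|v|\le cJ^{1/\nu}\}$. Then $J\mu(B)/2\le2cJ^{1/\nu}$, which is false for large $J$.

We turn to the slow particles, which might in principle be trapped, or be reflected by a barrier in phase space. Both possibilities will be excluded by showing that \emph{$T_1$ is ergodic with respect to $\mu$}. We use Hopf's ratio theorem \cite{Aaronson}. For a conservative measure-preserving map and integrable functions $p$ and $w>0$, it states that almost everywhere $\sum_jw_j=\infty$ and
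\begin{equation}
\sum_{0\le j<J}p_j\Big/\sum_{0\le j<J}w_j\longrightarrow F .
\label{hopf}
\end{equation}
Here $F$ is the conditional expectation of $p/w$ on the invariant sets, for the measure $w\,\dd\mu$. The backward sums have the same limit. Take $w=(1+v^2)^{-1}$, and take $p$ with $|p|\lesssim w$ depending on $U$ only in a bounded time window. Such $p$ are dense in $L^1(\mu)$, so it suffices to prove that $F$ is constant. As in Hopf's argument for geodesic flows \cite{Hopf}, we compare the forward and backward limits.

For integer $l$ let $F^l(x,v;U)=F(v,U(x+\cdot,l+\cdot))$. For almost every $U$ these are bounded functions on the phase plane, carried into each other by the motion. Equalities between them are meant almost everywhere in the plane. The sums diverge, so finitely many terms do not affect the limit. The forward limit thus shows that $F^l$ depends only on $U$ at times $\ge l$. The backward limit shows that it depends only on $U$ at times $\le l$.

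Let $\mathcal H$ be the countable set of rational linear combinations of rational translates of $C_U$. By the Cameron-Martin theorem \cite{Bogachev}, $U+h$ and $U$ have equivalent laws for each $h\in\mathcal H$. We may therefore fix a realization $U$ such that the preceding statements hold for all the fields $U+h$.

Given $h\in\mathcal H$, choose $l$ so that $h$ vanishes for $|t|\ge l$. For rational $\epsilon$, adding $\epsilon h$ to $U$ changes neither $F^{l}$ nor $F^{-l}$. If $\Psi_\epsilon$ is the map of the phase plane from time $-l$ to time $l$ in the field $U+\epsilon h$, then $F^l$ is invariant under $\Psi_\epsilon\circ\Psi_0^{-1}$. These maps are smooth in $\epsilon$ and preserve area. Differentiating at $\epsilon=0$ against a test function, we find that a smooth vector field $X_h$ annihilates $F^l$ as a distribution. Along a trajectory $x(t)$, its value is $(z(l),\dot z(l))$, where
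\begin{equation}
\ddot z+V_{xx}z=-\partial_x^{m+1}h(x(t),t),\qquad z(-l)=\dot z(-l)=0 .
\label{variation}
\end{equation}
For a solution $\zeta$ of $\ddot\zeta+V_{xx}\zeta=0$, the Wronskian $\dot\zeta z-\zeta\dot z$ at time $l$ equals
\begin{equation}
\int\dd t\,\zeta(t)\,\partial_x^{m+1}h(x(t),t).
\label{functional}
\end{equation}
If two choices of $h$ give independent linear functionals of $\zeta$, the two vector fields are independent, and $F^l$ is constant near the trajectory.

Call a trajectory singular if $F^0$ is not constant in any neighborhood of its point at time $0$. For a singular trajectory the functionals (\ref{functional}) are all proportional, so some $\zeta\not\equiv0$ is annihilated by all of them. By continuity this holds for every translate of $C_U$. A Fourier transform in the spatial translation then gives
\begin{equation}
\int\dd t\,c_k(t-s)\,\zeta(t)\,e^{ikx(t)}=0\qquad(s\in\mathbb R,\ k\ne0),\qquad c_k(t)=\int\dd x\,C_U(x,t)e^{-ikx}.
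\label{meanper}
\end{equation}
The function $c_k$ is supported in $[-1,1]$, and is not identically zero for $k$ in some open interval.

Suppose that a singular trajectory $x(t)$ exists. Choose $h\in\mathcal H$ that vanishes for $t\le0$ and has $\partial_x^{m+1}h(x(t),t)\not\equiv0$; a suitable translate of $C_U$ will do. Let $x_\epsilon$ be the trajectory in $U+\epsilon h$ that agrees with $x$ for $t\le0$. For rational $\epsilon$ it is singular too, because $F^0$ is unchanged. By (\ref{variation}), $\partial_\epsilon x_\epsilon|_{\epsilon=0}\not\equiv0$. Hence three small rational values of $\epsilon$ give trajectories $x_1,x_2,x_3$ that are pairwise distinct on some time interval. Each satisfies (\ref{meanper}) with its own $\zeta_i\not\equiv0$. For $t\le0$ the three $\zeta_i$ solve the same second order equation, so $\sum_i\alpha_i\zeta_i=0$ there for some $\alpha_i$, not all zero. The function
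\begin{equation}
\sum_{i=1}^3\alpha_i\zeta_i(t)\,e^{ikx_i(t)}
\label{three}
\end{equation}
thus vanishes for $t\le0$, and its convolution with $c_k(-t)$ vanishes identically. Titchmarsh's theorem \cite{Titchmarsh} states that the convolution of two nonzero continuous functions with supports bounded below is nonzero. So (\ref{three}) vanishes for all $t$ and all $k$ in an interval. Where the $x_i(t)$ are distinct, the exponentials are linearly independent functions of $k$. Therefore each $\alpha_i\zeta_i$ vanishes on a time interval, and so everywhere, which is a contradiction.

There is thus no singular trajectory, and $F^0$ is constant on the plane. The constant is invariant under spatial shifts of $U$. These shifts are mixing, since $C_U$ decays in $x$, so the constant is not random. This proves ergodicity.

Since $\mu$ is infinite, no nonzero function in $L^2(\mu)$ is invariant. The mean ergodic theorem then gives $J^{-1}\sum_{j<J}\langle p_j\rangle\to0$ for every $p\in L^2(\mu)$. The function $(1+|v|)^{-1/2}$ is a uniform limit of such $p$, so
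\begin{equation}
\frac1J\sum_{j<J}\big\langle(1+|v_j|)^{-1/2}+b_j\big\rangle\longrightarrow0 .
\label{notrap}
\end{equation}
This expresses the absence of trapping.

To describe the crossing of $v=0$, let $g_\pm(y)=\max(\pm y,0)^{n+1}$, for which $Lg_\pm=0$ away from the origin. Let $e^\pm$ be the error term of (\ref{step}) for $\varphi=g_\pm$. With $a=n+1$ we get $|e^\pm|\lesssim w$, where from now on $w=(1+|v|)^{-3/2}+b\in L^1(\mu)$. We claim that
\begin{equation}
\int e^+\dd\mu=\int e^-\dd\mu=(n+1)D .
\label{flux}
\end{equation}
Let $\varphi(u)$ be $g_\pm(u)$ times a smooth cutoff function of $u/R$. Then $\Phi$ and $\xi$ are integrable, and both $\Phi_1-\Phi$ and $\xi$ have zero integral. Hence $\int e\,\dd\mu=-\int_{v\ne0}L\varphi\,\dd v=(n+1)D$, the last value being the boundary term at $v=0$. As $R\to\infty$ we have $e\to e^\pm$ pointwise, with $|e|\lesssim w$ uniformly in $R$. Dominated convergence gives (\ref{flux}).

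We now pass to the limit. Fix $t_*>0$, and put $J_*=\lfloor t_*\lambda^\nu\rfloor$ and $Y_\lambda(t)=v(\lfloor\lambda^\nu t\rfloor)/\lambda$. Bound the maximum over $j\le J_*$ of the right side of (\ref{apriori}) by a sum of high powers, and use (\ref{upper}). This gives
\begin{equation}
\lambda^{-1}\max_{j\le J_*}\ \sup_{0\le t\le5}|v(j+t)-v(j)|\longrightarrow0\qquad\text{in mean square}.
\label{jumps}
\end{equation}
Consider compactly supported test functions, smooth away from $0$, of the form
\begin{equation}
f=c_0+c_+g_++c_-g_-+f_0,
\end{equation}
where near $0$ the function $f_0$ is a finite linear combination of powers $|y|^r$ with $r\ge\nu$. Then $Lf=Lf_0$ extends to a bounded continuous function. The function $f_0(u/\lambda)$ satisfies the hypotheses of (\ref{step}) with $a=\nu$ and $A\lesssim\lambda^{-\nu}$. So for $\varphi(u)=f(u/\lambda)$, linearity gives
\begin{equation}
\Phi_{j+1}-\Phi_j=\lambda^{-\nu}Lf(v_j/\lambda)+\xi_j+\lambda^{-n-1}(c_+e_j^++c_-e_j^-)+\rho_j ,
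\label{scaled}
\end{equation}
where $\sum_{j<J_*}\langle|\rho_j|\rangle\to0$ by (\ref{notrap}). Also $\max_{j\le J_*}|\Phi_j-f(v_j/\lambda)|\to0$ in mean square, by (\ref{jumps}).

First let $c_\pm=0$. Then $\langle\Phi_J|\F_J\rangle-\sum_{j<J}[\lambda^{-\nu}Lf(v_j/\lambda)+\langle\rho_j|\F_j\rangle]$ is a martingale. By Doob's inequality, $f(Y_\lambda(t))-\int_0^tLf(Y_\lambda)\dd s$ differs from a martingale by a term whose supremum tends to zero in mean. Apply this to a function of $y/R$ with values in $[0,1]$ that equals one near $0$ and zero for $|y|\ge R$. Optional stopping bounds the probability of reaching $|Y_\lambda|\ge R$ before $t_*$ by $O(R^{-\nu})+o(1)$. This containment bound, together with the martingale approximation for a dense algebra of test functions, implies tightness \cite[Ch.~3, Thms.~9.1, 9.4]{EK}. The functions that are constant near $0$ form such an algebra. By (\ref{jumps}) every limit $Y$ is continuous.

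Next we treat the terms $e^\pm$. Let $\ell_J=\lambda^{-n-1}\sum_{j<J}w_j$. Let $\theta$ be the first $J$ with $\ell_{J-4}>\Lambda$, or $J_*$ if that is smaller. It is a stopping time, since $w_j$ is $\F_{j+5}$-measurable. We have $\langle\max_{j\le J_*}w_j^2\rangle\lesssim\lambda^\nu=o(\lambda^{2n+2})$, so $\ell_\theta\le\Lambda+o(1)$ in mean square. By (\ref{hopf}), ergodicity and (\ref{flux}), both ratios $\sum e_j^\pm/\sum w_j$ converge almost surely to the same constant $\gamma>0$. Consequently
\begin{equation}
\max_{J\le\theta}\Big|\lambda^{-n-1}\sum_{j<J}e^\pm_j-\gamma\ell_J\Big|\longrightarrow0
\label{localtime}
\end{equation}
in probability. It also converges in mean, being bounded by a multiple of $\ell_\theta$.

Sum (\ref{scaled}) over $j<\theta$ for an $f$ with $c_+=1$, $c_-=0$, and take the mean. Since $f$ and $Lf$ are bounded, $\langle\ell_\theta\rangle$ is at most $o(1)$ plus a constant independent of $\Lambda$. Thus $\theta<J_*$ has probability $O(1/\Lambda)+o(1)$. Now take any $f$ with $c_+=-c_-$. By (\ref{localtime}) the terms $e^\pm$ cancel in (\ref{scaled}) up to time $\theta$. Multiply by a bounded continuous function of the past, sum between two times and take the mean. Removing the stopping at $\theta$ costs $O(1/\Lambda)+o(1)$. Letting $\lambda\to\infty$ and then $\Lambda\to\infty$, we conclude that
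\begin{equation}
f(Y(t))-\int_0^tLf(Y(s))\,\dd s\quad\text{is a martingale whenever }c_+=-c_- .
\label{mp}
\end{equation}

This property determines $Y$. Take $f=|y|^\nu$ near $0$, and apply (\ref{mp}) to $\epsilon^\nu f(y/\epsilon)$. As $\epsilon\to0$ these functions tend to zero, while $L$ applied to them tends boundedly to $\nu D$ at $y=0$ and to zero elsewhere. So $Y$ spends no time at $0$. Applying (\ref{mp}) to cutoffs of $g=g_+-g_-$ and of $g^2$ shows that $g(Y)$ is a local martingale with quadratic variation $\tau(t)=2D(n+1)^2\int_0^t|Y|^n\dd s$. Hence $g(Y(t))=\mathcal B(\tau(t))$ for a Brownian motion $\mathcal B$. Since $\dot\tau>0$ almost everywhere,
\begin{equation}
2D(n+1)^2\,t=\int_0^{\tau(t)}|\mathcal B(s)|^{-n/(n+1)}\dd s .
\end{equation}
This expresses $\tau$ in terms of $\mathcal B$, as in the Engelbert-Schmidt construction \cite{KS}. The law of $Y$ is therefore unique, and it is symmetric under $Y\to-Y$. Finally, (\ref{mp}) and (\ref{upper}) give, for $r=1,2,\dots$,
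\begin{equation}
\frac{\dd}{\dd t}\langle|Y|^{r\nu}\rangle=\nu^2D\,r\Big(r-1+\frac1\nu\Big)\langle|Y|^{(r-1)\nu}\rangle .
\end{equation}
So $|Y(t)|^\nu/(\nu^2Dt)$ has the moments of a Gamma law of shape $1/\nu$. These moments determine the law, which proves (\ref{density}). The position is the integral of the velocity, and (\ref{upper}) makes all rescaled moments uniformly integrable. This completes the proof of (\ref{main})--(\ref{moments}).

Simple examples show the difference from the Fokker-Planck classification. Let $\hat\kappa$ be the Fourier transform of $\kappa$. The PSD $k^{2r}e^{-k^2}|\hat\kappa(\omega)|^2$, with $r=0,1,2,\dots$, satisfies our hypotheses and has $D_{\rm FP}\sim|v|^{-2r-3}$. The predicted growth $\langle v^2\rangle\sim t^{2/(2r+5)}$ is correct for $r=0,1$. For $r=2$ the exponent is correct but the prefactor is not. For all $r\ge3$ the true exponent is $2/9$. It is also $2/9$ for the PSD $e^{-k^2-1/k^2}|\hat\kappa(\omega)|^2$, for which $D_{\rm FP}$ decays faster than every power.

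The explicit examples of Ref.~\cite{KF1} do not have a finite correlation time, so (\ref{main}) does not cover them. Their diffusion coefficient over a fixed time can nevertheless be found. Suppose that $V,V_1,V_2$ are jointly stationary polynomials in smooth Gaussian fields, with
\begin{equation}
\partial_tV+\partial_xV_1=0,\qquad \partial_tV_1+\partial_xV_2=0 .
\end{equation}
For any Gaussian potential with a Schwartz PSD and $m=2$, one can take $V_1=-U_{xt}$ and $V_2=U_{tt}$. Define the corrected energy
\begin{equation}
\mathcal E=\frac{v^2}2+V+\frac{V_1}{v}+\frac{V_2}{v^2}-\frac{VV_1}{v^3},
\end{equation}
dropping the last three terms when $|v|<1$. This expansion in $1/v$ is of the kind that underlies Benney's moment equations \cite{Benney}. For $|v|>1$, differentiation along (\ref{newton}) gives
\begin{equation}
\dot{\mathcal E}=\frac{\Theta}{v^2}+\frac{2V_2V_x-\partial_t(VV_1)}{v^3}-\frac{3VV_1V_x}{v^4},\qquad
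\Theta=\partial_t\big(V_2+\tfrac12V^2\big).
\end{equation}
Launch the particle with a large velocity $v_0$, and fix $t_*$. Define good points as before, using these fields and a time window containing $[0,t_*+1]$. Bad points contribute less than any power of $1/v_0$ to the moments. At good points the energy changes by $\Ot(1)$, so $v=v_0+\Ot(v_0^{-1})$ and $t(x)=x/v_0+\Ot(v_0^{-2})$. Therefore
\begin{equation}
\mathcal E(t_*)-\mathcal E(0)=v_0^{-3}\int_0^{v_0t_*}\Theta(x,x/v_0)\,\dd x+\Ot(v_0^{-3}).
\end{equation}
Assume that the correlation function of $\Theta$ is bounded, for $|t|\le t_*$, by an integrable function of $x$. Dominated convergence then gives
\begin{equation}
\lim_{v_0\to\infty}\frac{v_0^{5}}{2t_*}\big\langle[\mathcal E(t_*)-\mathcal E(0)]^2\big\rangle=\frac12\int\dd y\,\langle\Theta(y,0)\Theta(0,0)\rangle=:D_7 .
\label{finite}
\end{equation}
An energy change $\Delta\mathcal E$ corresponds to a velocity change $\Delta\mathcal E/v_0$, so the diffusion coefficient is $D_7|v|^{-7}$. In the Gaussian case $D_7$ is given by (\ref{D7}). This includes the PSD with an essential singularity considered in \cite{KF1}.

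For optical speckle $V=|\mathcal A|^2$, where $\mathcal A$ is a stationary circular Gaussian solution of $i\mathcal A_t=-\mathcal A_{xx}/2$. Its correlation function is $C_{\mathcal A}=V_0\int\dd k\,\varrho(k)e^{i(kx-k^2t/2)}$, with $\varrho$ the probability density of wave numbers. Here $V_1=\mathrm{Im}(\bar{\mathcal A}\mathcal A_x)$ and $V_2=|\mathcal A_x|^2-V_{xx}/4$. For uniform or Gaussian $\varrho$, all derivatives of $C_{\mathcal A}$ are $O(1/|x|)$ at bounded times. Every Wick term in the correlation function of $\Theta$ contains at least two of them, so (\ref{finite}) applies.

After Wick ordering, $\Theta$ is the sum of uncorrelated quadratic and quartic parts. The Fourier symbol of the quadratic part has the factor $k^2-k'^2$. That part is therefore an $x$-derivative and does not contribute to (\ref{finite}). The quartic part is the time derivative of $\frac12{:}|\mathcal A|^4{:}$, a field whose correlation function is $|C_{\mathcal A}|^4$. Hence
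\begin{equation}
D_7=-\frac12\,\partial_t^2\!\int|C_{\mathcal A}|^4\dd x\,\Big|_{t=0}
=\pi V_0^4\int\dd k\,\dd k_1\dd k_2\,k_1^2k_2^2\,\varrho(k)\varrho(k+k_1)\varrho(k+k_2)\varrho(k+k_1+k_2).
\end{equation}
For $\varrho$ uniform on $[-k_R,k_R]$, and for $\varrho$ Gaussian with variance $k_R^2$, the integral gives respectively
\begin{equation}
D_7=\frac{8\pi}{315}V_0^4k_R^3,\qquad D_7=\sqrt{\frac\pi8}\,V_0^4k_R^3 .
\end{equation}
In the first case $D_{\rm FP}$ vanishes for $|v|>k_R$, and in the second it decays as $e^{-v^2/k_R^2}$ \cite{KF1}. For $v$ of order $k_R$ the new term is smaller than $D_{\rm FP}(0)$ by a factor of order $(V_0/k_R^2)^2$. For weak potentials we thus expect a long plateau in $\langle v^2\rangle$, consistent with the simulations of \cite{KF1}, before the growth resumes.

In this Letter the universality classes of one-dimensional transport were derived from Newton's equation at fixed potential strength. For Gaussian potentials with a Schwartz correlation function and a finite correlation time, the complete list is:
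\begin{enumerate}
\item If $S(0,\cdot)\not\equiv0$, then $\langle v^2\rangle\sim t^{2/5}$ and $\langle x^2\rangle\sim t^{12/5}$.
\item If $S(0,\cdot)\equiv0$ and $\partial_k^2S(0,\cdot)\not\equiv0$, then $\langle v^2\rangle\sim t^{2/7}$ and $\langle x^2\rangle\sim t^{16/7}$.
\item For every other nonzero $S$, $\langle v^2\rangle\sim t^{2/9}$ and $\langle x^2\rangle\sim t^{20/9}$.
\end{enumerate}
The velocity laws in the first two cases confirm the Fokker-Planck predictions. The third case replaces all the remaining classes of Refs.~\cite{KF1,KF2}. No shaping of the PSD within this family makes the energy grow more slowly than $t^{2/9}$.

Some questions remain open. For speckle potentials we have proved only the finite-time result (\ref{finite}). We conjecture that the $t^{2/9}$ law holds there too, but a proof would have to do without independence in time. For non-Gaussian potentials the two terms of $W$ can be correlated and might cancel, so further classes may exist. It is also unknown how much of the classification carries over from particles to waves.

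\end{document}
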